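# Two neurons are as hard to fit as noise: optimal NP-hardness of overparameterized training

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $m$ examples in $\mathbb R^N$ are labelled exactly by a sum of two ReLUs. We prove that it is NP-hard, under randomized reductions, to find a one-hidden-layer ReLU network with $o(m/N)$ neurons that beats the best constant predictor by any fixed amount. Here $m$ may be an arbitrarily large polynomial in $N$. An efficient algorithm therefore needs $\Omega(m)$ parameters, the scale at which networks can memorize arbitrary labels.

Likewise, unless NP = RP, an intersection of two halfspaces cannot be learned with inverse-polynomial advantage by any function of polynomially many halfspaces. This was previously known for a constant number of halfspaces and constant advantage.

## 1. Introduction

Manurangsi and Reichman [MR] proved that it is NP-hard to fit two ReLUs to data that two ReLUs can fit. The standard objection to such results is that networks are trained with far more neurons than necessary. How much extra width makes training tractable? For one hidden layer, we show that in the worst case nothing short of memorization does.

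### 1.1 Previous results

**ReLUs.** Exact training is NP-hard for two units [MR, BJW, BDL] and for every fixed number $k\ge2$ of units [GKMR]. In these results the trained network has the same width as the target.

**Halfspaces.** Fitting two halfspaces is NP-hard [Meg, BR]. Alekhnovich et al. [ABFKP] proved hardness when the learner may output an intersection of any constant number of halfspaces. Their reduction is from hypergraph coloring, where the known gaps are subpolynomial even under quasipolynomial reductions [KS14].

Khot and Saket [KS08] ruled out accuracy $\frac12+\varepsilon$ by any function of a constant number of halfspaces. Ghoshal and Saket [GS] obtained the same conclusion for 2-term DNF targets. To our knowledge, hardness against even $N^{0.01}$ halfspaces or ReLUs was open for a target with two units.

**Average-case assumptions.** Representation-independent lower bounds [KlS, DV, Tie] need a target whose number of units grows with $N$. The fastest known learner for two halfspaces takes time $2^{\tilde O(\sqrt N)}$ [APS].

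### 1.2 Results

Write $[a]_+=\max(a,0)$. A *network of width $K$* is a function
$$x\mapsto a_0+\sum_{i=1}^K a_i[w_i\cdot x+\theta_i]_+$$
with arbitrary real parameters. Data sets are multisets.

Unless stated otherwise, "NP-hard" refers to randomized polynomial-time reductions from 3SAT with error $o(1)$. An efficient algorithm for such a problem gives NP ⊆ BPP, and hence NP = RP.

**Theorem 1 (two ReLUs).** For every $\varepsilon\in(0,\frac14)$ there is $\kappa>0$ such that the following holds for every integer $c\ge2$. Given $m\ge N^c$ examples $(x_i,y_i)\in\mathbb Z^N\times\{0,1\}$, with entries of magnitude $N^{O(c)}$, it is NP-hard to distinguish:

- **Yes:** there are $u,v\in\{0,1\}^N$ with $y_i=[u\cdot x_i]_++[v\cdot x_i]_+$ for all $i$.
- **No:** every network of width at most $\kappa m/N$ has mean squared error at least $\frac14-\varepsilon$.

Both parameters are essentially optimal. The constant $\frac12$ has error $\frac14$. Width $m$ suffices to fit any consistently labelled data in polynomial time [ZBHRV], while $m/N\ge m^{1-1/c}$. For points in general position, width $4\lceil m/N\rceil$ already fits arbitrary labels [BELM].

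**Theorem 2 (two halfspaces).** For every integer $c\ge2$, given $m\ge N^c$ examples in $\mathbb Z^N\times\{0,1\}$, with entries of magnitude $N^{O(c)}$, it is NP-hard to distinguish:

- **Yes:** an intersection of two halfspaces classifies every example correctly.
- **No:** for every $K$, every Boolean function of $K$ halfspaces has accuracy at most $\frac12+2NK/m$.

This covers threshold networks of any depth with $K$ units in the first layer.

**Corollary 3.** Unless NP = RP, neither of the following polynomial-time PAC learners exists.

1. A learner for sums of two ReLUs that outputs a one-hidden-layer ReLU network, of any width, with squared error below $\frac14-\varepsilon$ for a fixed $\varepsilon>0$.
2. A learner for intersections of two halfspaces that outputs an efficiently evaluable function of $\mathrm{poly}(N)$ halfspaces with accuracy $\frac12+1/\mathrm{poly}(N)$.

*Proof.* Run the learner on the uniform distribution over the data and evaluate its hypothesis. Coordinates have $O(c\log N)\le N$ bits. So for some $a$ independent of $c$, the hypothesis has at most $N^a$ units, and in case 2 its advantage is at least $N^{-a}$. Take $c\ge2a+2$. ∎

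Both theorems follow from one geometric statement.

**Theorem 4 (two hyperplanes).** Fix an integer $c\ge2$. There is a randomized polynomial-time algorithm that takes a 3SAT formula $\varphi$ of size $n$ and an integer $\rho\ge1$ in binary. It outputs $e\in\{0,1\}^N$ and $s=N^c$ points $x_1,\dots,x_s\in\mathbb Z^N$. The dimension $N$ depends only on $n$ and $c$, and the entries have magnitude at most $\rho N^{O(c)}$. Moreover:

- If $\varphi$ is satisfiable, there are $u,v\in\{0,1\}^N$ with $u\cdot e=v\cdot e=1$ such that, for every $i$, one of $u\cdot x_i$ and $v\cdot x_i$ is $0$ and the other is at most $-2\rho$.
- If $\varphi$ is unsatisfiable, then with probability $1-o(1)$ every affine hyperplane not parallel to $e$ meets at most $2N$ of the segments $x_i+[-\rho,\rho]e$.

So either two hyperplanes contain all $N^c$ points, or no hyperplane transverse to $e$ comes near more than $2N$ of them.

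**Theorem 5 (extensions).**

**(a) Other activations.** Fix an activation $\sigma$ that is $C^2$ away from $0$, with $\sup_{a\ne0}a^2|\sigma''(a)|<\infty$. The No case of Theorem 1 extends to $\sigma$-networks with arbitrary hidden weights and with output weights of magnitude at most $2^{N^c}$. The entries then have polynomially many bits.

**(b) ReLU classifiers.** For every $\varepsilon>0$ there is $\kappa>0$ such that, for every $c\ge2$ and with $m\ge N^c$, the following cases are NP-hard to distinguish. Either a network of width $O(1/\varepsilon)$ computes the 0/1 labels exactly, or every thresholded network of width at most $\kappa m/N$ has accuracy at most $\frac12+\varepsilon$.

**(c) Deterministic reductions.** Theorems 1 and 2 hold under deterministic reductions for hypotheses with at most $N^c$ units. The accuracy bound in Theorem 2 becomes $\frac12+N^{-c}$, and the entries have polynomially many bits.

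**(d) Superpolynomial width.** Theorems 1 and 2 hold with $m\ge2^{(\log N)^{1.1}}$ and entries of magnitude $m^{O(1)}$, under randomized reductions running in time $n^{O(\log n)}$.

Part (a) includes sigmoid, tanh, softplus and GELU. For each of these, two suitably scaled neurons fit the Yes instances to any desired accuracy.

We also treat the original setting of Blum and Rivest.

**Theorem 6 (Boolean inputs).** For every $c$, given labelled points in $\{0,1\}^{N'}$, it is NP-hard to distinguish whether they are consistent with an intersection of two halfspaces with 0/1 weights, or with no intersection of $(N')^c$ halfspaces.

The restriction to shallow networks in Theorem 1 cannot be dropped.

**Proposition 7 (depth helps).** Given $B$-bit integer data fit exactly by a sum of two ReLUs, one can find in polynomial time a deep ReLU network that fits the data exactly and has size $\mathrm{poly}(N,B)$, independent of $m$.

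We do not resolve whether intersections of two halfspaces can be learned in polynomial time with unrestricted hypotheses.

### 1.3 The idea

Our points are low-degree polynomials in the bits of a PCP proof, so a weight vector is a linear functional on polynomials. Choose a random $\pm1$-valued polynomial $F$. Evaluation at a correct proof annihilates either all multiples of $\mathbf 1[F=1]$ or all multiples of $\mathbf 1[F=-1]$. This gives the two hyperplanes.

For an unsatisfiable formula, we need every fixed functional to imitate this behavior with probability at most $N^{-c}$. Ordinary repetition does not achieve this. Degree $D$ costs dimension $n^{\Theta(D)}$ and gives error $n^{-\Theta(D)}$, so the error remains a fixed power of the dimension.

We instead build $F$ from a function of degree $2^j$ that stays nonconstant when fewer than $3^j$ inputs are fixed. This gives error $n^{-\Omega(3^j)}$ in dimension $n^{O(j2^j)}$. The difficulty is that the functional need not be positive, and it is defined only in degree far below the number of inputs of $F$. Lemma 9 handles this by forcing the value of $F$ using only low-degree information.

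## 2. Two ingredients

Throughout, $n$ is sufficiently large and logarithms have base 2.

### 2.1 A system of blocks

We use the PCP theorem of Dinur, Fischer, Kindler, Raz and Safra [DFKRS], as restated in the introduction of [DHK].

> Let $\delta=2^{-\sqrt{\log n}}$. There are a constant $q$ and a polynomial-time reduction from 3SAT formulas of size $n$ to systems of $q$-ary constraints over an alphabet of size $\delta^{-O(1)}$. Satisfiable formulas give satisfiable systems. For unsatisfiable formulas, every assignment satisfies at most a $\delta$ fraction of the constraints.

By duplicating symbols, we assume that the alphabet consists of all bit strings of some length. Put $L=\lfloor\delta^{-1/(2q)}\rfloor=2^{\Theta(\sqrt{\log n})}$.

**Lemma 8.** One can construct in polynomial time a multiset of sets of variables, called *blocks*, with the following properties.

1. The variables of each constraint lie together in some block.
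2. There are fewer than $M=n^A$ pairs (block, assignment to the block), where $A$ is an absolute integer constant.
3. Suppose $\varphi$ is unsatisfiable. Give each variable $X$ a list $\Lambda_X$ of values, such that each constraint has a satisfying assignment drawn from the lists. Then all but a $1/n$ fraction of the blocks contain a variable with $|\Lambda_X|\ge L$.

*Proof.* Put a regular graph on the constraints, with degree $\delta^{-O(1)}$ and with all nontrivial normalized eigenvalues at most $\sqrt\delta$ in absolute value. A power of a constant-degree expander suffices. For each walk of $\ell=\lceil4\sqrt{\log n}\rceil$ steps, form the block of all variables in the constraints visited. Property 1 is clear. Property 2 holds because $\delta^{-O(\ell)}=n^{O(1)}$.

Call a constraint *narrow* if all its variables have lists shorter than $L$. A random assignment from the lists satisfies each narrow constraint with probability at least $L^{-q}$. So the fraction of narrow constraints is at most $\delta L^q\le\sqrt\delta$.

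A random $\ell$-step walk stays in a set of density $\beta$ with probability at most $(\beta+\lambda)^\ell$, where $\lambda$ is the eigenvalue bound [HLW, Theorem 3.6]. Here this is at most $(2\sqrt\delta)^\ell\le1/n$. ∎

### 2.2 A function that can be steered in low degree

For an integer $j\ge0$, put
$$k=4^j,\qquad d=2^j,\qquad t=3^j.$$

**Lemma 9.** There is an explicit $f:\{\pm1\}^k\to\{\pm1\}$ of degree at most $d$ with the following property. For every $Z\subseteq[k]$ with $|Z|<t$, there are a set $S\subseteq[k]\setminus Z$ of size $d$ and maps
$$\pi_b:\{\pm1\}^{[k]\setminus S}\to\{\pm1\}^S\qquad(b=\pm1)$$
such that:

1. $f(\pi_b(y),y)=b$ for every $y$.
2. For every $\gamma\in\{\pm1\}^S$, the function $y\mapsto\mathbf 1[\pi_b(y)=\gamma]$ has degree at most $jd$.

*Proof.* Let
$$g(y_1,y_2,y_3,y_4)=\tfrac12(y_1y_2+y_2y_3+y_3y_4-y_1y_4).$$
Fixing $y_1,y_3$ leaves $\pm y_2$ or $\pm y_4$, so $g$ is $\pm1$-valued. Fixing $y_2,y_4$ leaves $\pm y_1$ or $\pm y_3$. Fixing any other pair leaves a polynomial with a nonzero quadratic term. Thus $g$ takes both values after any two inputs are fixed.

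Let $f_0(y)=y$. Let $f_j$ be $g$ applied to copies of $f_{j-1}$ on four disjoint groups of inputs. Then $f=f_j$ has degree at most $2^j$.

We use induction on $j$. For $j=0$, the set $Z$ is empty, and we take $S=\{1\}$ and $\pi_b=b$.

For $j\ge1$, at least two groups contain fewer than $3^{j-1}$ elements of $Z$. Apply the induction hypothesis in two such groups, and let $S$ be the union of the two resulting sets. Define $\pi_b$ as follows. Evaluate $f_{j-1}$ on the other two groups. As a function of these two bits, choose outputs for the two selected groups that make $g$ equal $b$. Then apply the inductive maps that produce those outputs.

Property 1 holds by construction. The indicator of $\pi_b(y)=\gamma$ is a sum over the four values of the two evaluated bits. Each term is a product of two indicators of degree at most $2^{j-1}$ and two of degree at most $(j-1)2^{j-1}$. Its degree is at most $j2^j$. ∎

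The function $g$ is Ambainis's function [Amb]. The gap between degree and certificate size for its iterates is used in [OSTWZ], and gaps of this kind underlie the rank separation of [NW].

## 3. A test for linear functionals

Fix $1\le j\le0.4\log\log n$ and set
$$D=(j+3)d,\qquad\eta=M^{-2D}.$$

Let $z$ be the vector of bits encoding an assignment to the constraint system. For a block $B$ and an assignment $a$ to it, let $I_{B,a}(z)$ be the indicator that $z$ agrees with $a$.

An *$r$-cell* is a nonzero product of at most $r$ such indicators. The constant $1$ is a $0$-cell, and there are at most $M^r$ $r$-cells. Every cell is the indicator of a partial assignment. We call the cell *violating* if this partial assignment sets all the variables of some constraint and falsifies it.

Let $V$ be the real span of the $D$-cells. It has a basis of at most $M^D$ multilinear monomials in $z$, namely those supported in a union of at most $D$ blocks. By Möbius inversion, a 0/1-valued function in $V$ has integer coefficients of magnitude at most $M^D$ in this basis.

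**The test.** Choose independent uniform blocks $B_1,\dots,B_k$. For each $i$, independently choose a uniform function $h_i$ from the assignments of $B_i$ to $\{\pm1\}$. Put
$$Y_i(z)=h_i(z|_{B_i}),\qquad F=f(Y_1,\dots,Y_k).$$
For $b=\pm1$, let the list $\mathcal G_b$ consist of

- all violating $D$-cells, and
- all products $\mathbf 1[F=b]\cdot I$, where $I$ is a $(D-d)$-cell.

Each $Y_i$ is a signed sum of 1-cells, and $f$ has degree at most $d$. So $\mathcal G_b$ consists of at most $2M^D$ functions, each 0/1-valued and in $V$.

**Completeness.** Suppose $z^*$ satisfies every constraint and $F(z^*)=b$. Then every member of $\mathcal G_{-b}$ vanishes at $z^*$. The member $\mathbf 1[F=b]$ of $\mathcal G_b$ equals $1$ there.

**Proposition 10 (soundness).** Suppose $\varphi$ is unsatisfiable. For every linear $w:V\to\mathbb R$ with $w(1)=1$, and each $b=\pm1$,
$$\Pr\big[\,|w(G)|\le\eta\text{ for all }G\in\mathcal G_b\,\big]\le n^{-t/2}.$$

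*Proof.* We may assume that $|w(I)|\le\eta$ for every violating $D$-cell $I$, since otherwise the probability is zero.

For $r\le2d$, call $J$ *$r$-heavy* if it is an $r$-cell and $|w(J)|\ge M^{-r}$. Heavy cells are not violating. For any block $B$ we have $J=\sum_aJI_{B,a}$, a sum of fewer than $M$ terms. This gives:

> $(*)$ If $J$ is $r$-heavy, $r<2d$, and $B$ is any block, then some $JI_{B,a}$ is $(r+1)$-heavy.

**Step 1: a heavy cell has many extensions to almost every block.** Let $J$ be $r$-heavy with $r\le2d-2$. Call $B$ *rich for $J$* if there are $L$ different assignments to $B$, each fixed by some $(r+2)$-heavy cell refining $J$. We claim that all but a $1/n$ fraction of the blocks are rich for $J$.

Let $\Lambda_X$ be the set of values given to $X$ by $(r+1)$-heavy cells refining $J$. Given a constraint, apply $(*)$ to a block containing it. The resulting cell is not violating, so it supplies a satisfying assignment to that constraint drawn from the lists.

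By Lemma 8, all but a $1/n$ fraction of the blocks $B$ contain a variable $X$ with $|\Lambda_X|\ge L$. Take cells witnessing $L$ different values of $X$, and extend each to $B$ using $(*)$. The resulting assignments to $B$ differ at $X$. This proves the claim.

**Step 2: expose the blocks in order.** We declare each position $i=1,\dots,k$ good or bad. For every set $T$ of at most $d$ good positions, we maintain cells $J_{T,1},\dots,J_{T,L}$ such that:

- each $J_{T,\ell}$ is $2|T|$-heavy and fixes $B_i$ for every $i\in T$;
- for each $i\in T$, these $L$ cells give $L$ distinct assignments to $B_i$.

Start with $J_{\emptyset,\ell}=1$ for every $\ell$. Declare $i$ *good* if $B_i$ is rich for every previously constructed $J_{T,\ell}$ with $|T|<d$.

If $i$ is good, then for each such $T$ we choose heavy refinements $J_{T\cup\{i\},\ell}$ of $J_{T,\ell}$ for $\ell=1,\dots,L$ in turn. Each time there are $L$ available assignments to $B_i$, so we can pick one not yet used. This preserves both properties.

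Given the earlier blocks, position $i$ is bad with probability at most $Lk^d/n$, by Step 1. Since $Lk^{d+1}=n^{o(1)}$,
$$\Pr[\text{at least }t\text{ positions are bad}]\le\binom kt\Big(\frac{Lk^d}{n}\Big)^t\le n^{-2t/3}.$$

Now fix blocks for which fewer than $t$ positions are bad. Lemma 9 gives a set $S$ of $d$ good positions and a map $\pi_b$. Write $J_\ell=J_{S,\ell}$. None of these choices depends on the functions $h_i$.

**Step 3: each $J_\ell$ gives an independent chance of failing the test.** Fix $h_i$ for all $i\notin S$. For $\gamma\in\{\pm1\}^S$, define
$$P_\gamma(z)=\mathbf 1\big[\pi_b((Y_i(z))_{i\notin S})=\gamma\big].$$

As a polynomial in the $Y_i$, this has degree at most $jd$. It therefore has at most $(k+1)^{jd}\le M^{jd}$ monomials, each with coefficient at most 1 in absolute value. Each monomial is a signed sum of at most $M^{jd}$ cells. So $P_\gamma$ is a linear combination of $jd$-cells whose coefficients have total absolute value at most $M^{2jd}$. In particular, $J_\ell P_\gamma\in V$.

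Since $\sum_\gamma P_\gamma=1$, for each $\ell$ we can choose $\gamma_\ell$ with
$$|w(J_\ell P_{\gamma_\ell})|\ge2^{-d}M^{-2d}.$$

Now draw $h_i$ for $i\in S$. On the support of $J_\ell$, the vector $(Y_i)_{i\in S}$ is a constant $\beta_\ell$. For each $i\in S$, the $L$ cells query $h_i$ at distinct inputs. So $\beta_1,\dots,\beta_L$ are independent and uniform in $\{\pm1\}^S$. The probability that $\beta_\ell\ne\gamma_\ell$ for all $\ell$ is
$$(1-2^{-d})^L\le n^{-t}.$$
Here we used $d\le(\log n)^{0.4}$, $t\le\log n$ and $L=2^{\Theta(\sqrt{\log n})}$.

Suppose that $\beta_\ell=\gamma_\ell$. By Lemma 9, $F=b$ throughout the support of $J_\ell P_{\gamma_\ell}$. Hence, as functions,
$$J_\ell P_{\gamma_\ell}=\mathbf 1[F=b]\,J_\ell P_{\gamma_\ell}.$$
Expanding $P_{\gamma_\ell}$ on the right gives a $jd$-cell $I$ with
$$\big|w(\mathbf 1[F=b]\,J_\ell I)\big|\ge2^{-d}M^{-2d-2jd}>\eta.$$
The product $J_\ell I$ is nonzero, and $2d+jd=D-d$, so it is a $(D-d)$-cell. Thus some $G\in\mathcal G_b$ has $|w(G)|>\eta$.

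The exceptional events have total probability at most $n^{-2t/3}+n^{-t}\le n^{-t/2}$. ∎

## 4. Proof of Theorem 4

A standard sample-compression argument passes from one functional to all of them.

**Lemma 11.** Let $Q_1,\dots,Q_s$ be independent random polyhedra in $\mathbb R^N$, each given by at most $\Gamma$ weak linear inequalities. Suppose $\Pr[w\in Q_i]\le s^{-3}$ for every $w$ and $i$. Then the probability that some point lies in at least $N+\ell$ of them is at most $(s\Gamma+1)^Ns^{-2\ell}$.

*Proof.* Suppose $N+\ell$ of the polyhedra intersect. A minimal nonempty face of their intersection is an affine subspace, obtained by turning at most $N$ of the inequalities into equations. Its point of minimum norm is determined by those inequalities and lies in all $N+\ell$ polyhedra.

There are at most $(s\Gamma+1)^N$ choices for the indices of the inequalities. Fix one, and condition on the at most $N$ polyhedra involved. The point, if it exists, is now fixed. The probability that $\ell$ other polyhedra contain it is at most $\binom s\ell s^{-3\ell}\le s^{-2\ell}$. ∎

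**Parameters.** Put $N=2M^D$ and $s=N^c$. Choose the constant $j$ so large that
$$n^{-t/2}\le s^{-3}/3.\tag{1}$$
This is possible because $s\le n^{c(AD+1)}$ and
$$\frac tD=\frac{3^j}{(j+3)2^j}\longrightarrow\infty.$$

**Construction.** Embed $V\oplus V$ in $\mathbb R^N$ using the monomial basis, padding with zero coordinates. Let $e=(1,1)$ be the pair of constant polynomials, and put $R=6s^3/\eta$.

Generate each of the $s$ points independently as follows. Run the test, draw an independent uniform $g_G\in\{1,\dots,R\}$ for each entry of the two lists, and output
$$x=-2\rho\Big(\sum_{G\in\mathcal G_{+1}}g_GG,\ \sum_{G\in\mathcal G_{-1}}g_GG\Big).\tag{2}$$
This takes polynomial time. The entries are integers of magnitude $O(\rho s^3N^4)$.

**Satisfiable case.** Let $z^*$ be a satisfying assignment. Let $u$ evaluate the first component at $z^*$, and let $v$ evaluate the second. These are 0/1 vectors with $u\cdot e=v\cdot e=1$. By completeness of the test, one of $u\cdot x$ and $v\cdot x$ is zero and the other is at most $-2\rho$.

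**Unsatisfiable case.** A hyperplane not parallel to $e$ has an equation $w\cdot x+\theta=0$ with $w\cdot e=1$. It meets the segment at $x$ exactly when
$$|w\cdot x+\theta|\le\rho.\tag{3}$$

Fix $(w,\theta)$, and view $w$ as a pair of functionals $(w_{+1},w_{-1})$ on $V$. For some $b$ we have $w_b(1)\ge\frac12$. Apply Proposition 10 to $w_b/w_b(1)$. Except with probability $n^{-t/2}$, some $G\in\mathcal G_b$ has $|w_b(G)|>\eta/2$.

Condition on such a test and on all coefficients other than $g_G$. Changing $g_G$ by one changes $w\cdot x$ by more than $\rho\eta$. So at most $2/\eta+1\le3/\eta$ values of $g_G$ satisfy (3). Therefore (3) has probability at most
$$n^{-t/2}+\frac3{\eta R}\le s^{-3}.$$

The pairs $(w,\theta)$ with $w\cdot e=1$ form an $N$-dimensional affine space, and (3) consists of two inequalities. Apply Lemma 11 with $\Gamma=2$ and $\ell=N$. The failure probability is at most $((2s+1)/s^2)^N=o(1)$. ∎

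## 5. From segments to networks

### Proof of Theorem 2

As in [KS08], we use pairs of nearby points with opposite labels. Take $\rho=1$. Label $x_i-e$ by 1 and $x_i+e$ by 0, so $m=2s$.

In the Yes case, the intersection $\{u\cdot x\le0\}\cap\{v\cdot x\le0\}$ is correct on every example.

In the No case, each halfspace separates at most $2N$ pairs. A function of $K$ halfspaces gets exactly one point right in each pair that none of them separates. So it gets at most $s+2NK$ examples right. ∎

### Proof of Theorem 1

Let $r=\lceil2/\varepsilon\rceil$ and $\rho=2r$. On each segment, place $2r$ examples $x_i+\alpha e$:

| Position $\alpha$ | Label $y$ | Copies |
|---|---|---|
| $1$ | $1$ | $r$ |
| $0$ | $0$ | $r-1$ |
| $-r$ | $0$ | $1$ |

Thus $m=2rs$. In the Yes case, one of the two ReLUs equals $[\alpha]_+=y$ and the other is zero.

Over the examples on one segment,
$$\mathbb E\alpha=0,\qquad\operatorname{Var}\alpha=\frac{r+1}2,\qquad\operatorname{Cov}(\alpha,y)=\frac12,\qquad\operatorname{Var}y=\frac14.$$
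So every affine function of $\alpha$ has mean squared error at least
$$\frac14-\frac1{2(r+1)}\ge\frac14-\frac\varepsilon4.$$

Consider the No case. A neuron with $w\cdot e=0$ is constant on every segment. Any other neuron is affine on all but at most $2N$ segments. A network of width $K$ is therefore affine on all but at most $2NK$ segments, and its error is at least
$$\Big(1-\frac{2NK}s\Big)\Big(\frac14-\frac\varepsilon4\Big).$$
With $\kappa=\varepsilon/(4r)$ and $K\le\kappa m/N$, we have $2NK/s\le\varepsilon$. The error is then at least $\frac14-\frac\varepsilon2$. ∎

### Proof of Theorem 5

**(a)** Use the data of Theorem 1 with a larger $\rho\ge2r$, and let $C=\sup a^2|\sigma''(a)|$. Along a segment, a neuron with $\lambda=w\cdot e\ne0$ has the form $\sigma(\lambda(\alpha-\alpha_0))$. On all but $2N$ segments, $|\alpha_0|>\rho$. On those segments, for $|\alpha|\le r$, its second derivative has magnitude at most
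$$\frac C{(\alpha-\alpha_0)^2}\le\frac{4C}{\rho^2}.$$

So outside $2NK$ segments, the network is within $2Cr^2K2^{N^c}/\rho^2$ of an affine function on the examples of each segment. Choose $\rho$, with polynomially many bits, to make this at most $\varepsilon/4$ for all $K\le m$. The error bound on each such segment drops by at most $\varepsilon/4$, which the proof of Theorem 1 allows.

**(b)** Take $r=\lceil1/\varepsilon\rceil$ and $\rho=2r$. For $\alpha=0,\dots,2r-1$, label $x_i+\alpha e$ by $\alpha\bmod2$. Put
$$\psi(a)=[a]_++2\sum_{i=1}^{2r-2}(-1)^i[a-i]_+.$$
In the Yes case, $\psi(u\cdot x)+\psi(v\cdot x)$ computes the labels.

A thresholded affine function changes value at most once along a segment, so it gets at most $r+1$ of the $2r$ labels right. In the No case, the accuracy is therefore at most $\frac12+\frac1{2r}+2NK/s$. Take $\kappa=\varepsilon/(8r)$.

**(c)** We make the sample space of (2) polynomial in size and output all its points. It suffices that (3) has probability at most $p=N^{-2c}$ for each fixed $(w,\theta)$. Then $N^c$ hyperplanes meet at most an $N^{-c}$ fraction of the segments, and the preceding proofs apply. Choose $j$ so that $n^{-t/2}\le p/2$.

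In Step 3 of Proposition 10, use only $L_0=2^dt\lceil\log n\rceil=O(\log n)$ of the cells. Draw the $h_i$ independently from a family in which any $L_0$ values are within statistical distance $n^{-t}$ of uniform. Explicit families of polynomial size exist [NN]. Step 3 now fails with probability at most $(d+1)n^{-t}$, so Proposition 10 still holds.

Number the entries of the two lists as $G_1,G_2,\dots$. There are at most $\Gamma=2N$ of them. Set
$$R=2\Gamma/p,\qquad\Lambda=(\Gamma+1)(R+1)^\Gamma/\eta,\qquad g_{G_i}=\Lambda\xi^i,$$
where $\xi$ is uniform in $\{1,\dots,R\}$.

Except with probability $p/2$ over the test, $w\cdot x+\theta$ is a polynomial in $\xi$ of degree at most $\Gamma$ with a coefficient of magnitude greater than $\rho\Lambda\eta$. If (3) held for $\Gamma+1$ values of $\xi$, Lagrange interpolation would bound every coefficient by $\rho(\Gamma+1)(R+1)^\Gamma=\rho\Lambda\eta$. So (3) has probability at most $p/2+\Gamma/R=p$.

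**(d)** Take $j=\lfloor0.4\log\log n\rfloor$ and $s=\lceil2^{(\log N)^{1.1}}\rceil$. Then $\log N=O((\log n)^{1.4}\log\log n)$, so $\log s=O((\log n)^{1.55})$. On the other hand, $t\log n=\Omega((\log n)^{1.63})$. Thus (1) holds, and the proofs are otherwise unchanged. The reduction takes time $\mathrm{poly}(s)\le n^{O(\log n)}$. ∎

## 6. Boolean inputs

We use a head-and-tail estimate in the style of Montgomery-Smith [MS].

**Lemma 12.** There are absolute constants $c_1,C_1>0$ with the following property. Let $W\in\mathbb R^{N'}$ and $1\le h\le N'$. Obtain $W'$ from $W$ by zeroing its $h$ coordinates of largest magnitude. Let $X$ and $X'$ each be a vector of independent bits with means in $[\frac14,\frac34]$, and suppose $\mathbb E\,W'\cdot X'\le\mathbb E\,W'\cdot X$. Then for some $\lambda$,
$$\Pr[W\cdot X<\lambda]\le2e^{-c_1h},\qquad\Pr[W\cdot X'\le\lambda]\ge e^{-C_1h}.$$

*Proof.* Let $Z$ be a centered weighted sum of such bits, with weights of Euclidean norm $\nu$. Then $\mathbb EZ^2\ge3\nu^2/16$ and $\mathbb EZ^4\le3\nu^4$. By Hölder's inequality, $\mathbb E[-Z]_+=\frac12\mathbb E|Z|=\Omega(\nu)$. The Paley–Zygmund inequality then gives an absolute $c_0\in(0,\frac18]$ with
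$$\Pr[Z\le-c_0\nu]\ge c_0.\tag{4}$$

Call the $h$ largest coordinates the *head* and the others the *tail*. Let $a$ be the smallest magnitude in the head, $\mu$ the minimum possible contribution of the head, and $\nu=\|W'\|_2$. Put
$$\lambda=\mu+\frac{ah}8+\mathbb E\,W'\cdot X-\frac{c_0}2\nu\sqrt h.$$

By Hoeffding's inequality, the head of $W\cdot X$ is at least $\mu+ah/8$ except with probability $e^{-h/32}$. The tail is at least its mean minus $\frac{c_0}2\nu\sqrt h$ except with probability $e^{-c_0^2h/2}$. This proves the first bound.

For the second bound, the head of $W\cdot X'$ equals $\mu$ with probability at least $4^{-h}$. The tail is independent of the head, and there are two cases.

- If $\nu\le2a\sqrt h$, it suffices that the tail is at most its mean. By (4), this has probability at least $c_0$.
- Otherwise every squared tail weight is less than $\nu^2/(4h)$. Greedily split the tail into $h$ groups, each of squared norm at least $\nu^2/(2h)$. Applying (4) to every group shows that the tail is at least $c_0\nu\sqrt{h/2}$ below its mean with probability at least $c_0^h$.

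In both cases $W\cdot X'\le\lambda$ with probability at least $(c_0/4)^h$. ∎

### Proof of Theorem 6

Assume $c$ is an integer. Keep $N=2M^D$ and $e$ as before. Put $N'=N^{11}$ and $s=(N')^{c+2}$, and choose $j$ so that (1) holds.

**Centers.** For a test, let
$$x=\Big(\sum_{G\in\mathcal G_{+1}}G,\ \sum_{G\in\mathcal G_{-1}}G\Big).$$
Its *negative center* is $x-\frac\eta2e$. Its *positive centers* are the at most $4N$ points $x\pm\hat G$, where $\hat G$ is an entry of one of the lists placed in the corresponding component. All centers have entries of magnitude at most $N^2$.

If $\varphi$ is satisfiable, then $u$ and $v$ are both nonnegative on every positive center. One of them equals $-\eta/2$ on the negative center.

If $\varphi$ is unsatisfiable, then for each fixed $w\in\mathbb R^N$ the following holds with probability at least $1-n^{-t/2}$:

> $(**)$ Some positive center has $w$-value at most that of the negative center.

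Indeed, if $w\cdot e\le0$, one point of any pair $x\pm\hat G$ works. Otherwise scale so that $w\cdot e=1$. As in Section 4, Proposition 10 then supplies $\hat G$ with $|w\cdot\hat G|>\eta/2$.

**Rounding.** To round a center $a$, replace each coordinate $a_i$ by $N^{10}$ independent bits of mean $\frac12+a_i/(4N^2)$. Draw $s$ independent tests. For each, output one rounding of its negative center with label 0, and $P$ roundings of each positive center with label 1. Choose $h=O(\log s)$ and $P=s^{O(1)}$ so that
$$2e^{-c_1h}\le s^{-3}/3,\qquad(1-e^{-C_1h})^P\le s^{-3}/3.$$

**Yes case.** Give every bit of coordinate $i$ the weight $u_i$. Place the threshold at the expected sum for a center with $u\cdot a=-\eta/4$. Do the same for $v$.

Since $\eta=4/N^2$, a misclassification requires a sum of at most $N^{11}$ bits to deviate from its mean by $N^6/4$. This has probability $O(e^{-N/8})$. By a union bound, all examples are classified correctly with probability $1-o(1)$.

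**No case.** For test $i$, with negative example $X_i^-$, let
$$Q_i=\{W:\ W\cdot(X-X_i^-)\ge1\text{ for every positive example }X\text{ of test }i\}.$$

Fix $W$, and form $W'$ as in Lemma 12. For a rounding $X$ of $a$, the mean $\mathbb E\,W'\cdot X$ equals $w\cdot a$ plus a constant, for a vector $w$ determined by $W$. Combining $(**)$ with Lemma 12 gives $\Pr[W\in Q_i]\le s^{-3}$.

Each $Q_i$ has $s^{O(1)}$ inequalities. By Lemma 11 with $\ell=O(N')$, with probability $1-o(1)$ every $W$ lies in only $O(N')$ of the $Q_i$.

Consider a halfspace containing all positive examples. After scaling, its inward normal lies in $Q_i$ for every $X_i^-$ that it excludes. So it excludes $O(N')$ negative examples. A consistent intersection therefore needs $\Omega(s/N')>(N')^c$ halfspaces. ∎

## 7. Proof of Proposition 7

We use vanishing polynomials, as in generalized principal component analysis [VMS]. Write the target as
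$$g=[\ell_1]_++[\ell_2]_+=\max(0,\ell_1,\ell_2,\ell_1+\ell_2),$$
with $\ell_1,\ell_2$ affine. Let $\Psi(x,y)$ be the vector of all monomials of degree at most 4. Let $U$ be the span of the vectors $\Psi(x_i,y_i)$. Gaussian elimination finds $O(N^4)$ examples that span $U$.

Define $H(x)$ to be the largest integer $y$ with $\Psi(x,y)\in U$, or $0$ if there is none. The polynomial
$$y\,(y-\ell_1(x))\,(y-\ell_2(x))\,(y-\ell_1(x)-\ell_2(x))$$
vanishes on the data, and hence whenever $\Psi(x,y)\in U$. So every admissible $y$ is at most $g(x)$. At a training point, $y_i=g(x_i)$ is admissible. Thus $H(x_i)=y_i$.

To evaluate $H$, substitute $x$ into a basis of the polynomials that annihilate $U$. This gives univariate polynomials of degree at most 4. They are not all zero, because the displayed polynomial is monic in $y$. Their common integer roots can be found in time $\mathrm{poly}(N,B)$.

Convert this computation into a Boolean circuit. On integers, $\mathbf 1[a\ge1]=[a]_+-[a-1]_+$. So a ReLU network of size $\mathrm{poly}(N,B)$ can extract the input bits one at a time and simulate the circuit. ∎

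The instances of Theorem 1 have $B=O(c\log N)$. On its Yes instances, an efficient algorithm therefore finds an exact deep network of size $N^{O(1)}$, with an exponent independent of $c$. Unless NP = RP, no efficient algorithm always finds a one-hidden-layer network of width $\kappa N^{c-1}$ that improves on the constant predictor by more than $\varepsilon$.
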